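# Smaller weak ε-nets for convex sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and $\gamma>0$, every finite set in $\mathbb R^d$ has a weak $1/r$-net for convex sets of size $O(r^{d-1+\gamma})$. This improves Rubin's bounds in all these dimensions; in $\mathbb R^3$ the exponent drops from $2.558$ to $2$. For points with $b$-bit integer coordinates we obtain the exponent $\lceil d/2\rceil$, at the cost of a factor polynomial in $b$ and $\log r$. We also double, asymptotically in $d$, the exponent in the best lower bound. For subsets of polynomial-size grids, these results determine the optimal size in dimensions $2$ and $4$ up to logarithmic factors.

## 1. Introduction

Let $P$ be a set of $n$ points in $\mathbb R^d$. Call $S\subseteq P$ *heavy* if $|S|\ge n/r$. A set of points *pierces* $S$ if it meets $\operatorname{conv}S$. A *weak $1/r$-net* for $P$ is a subset of $\mathbb R^d$ that pierces every heavy set. Let $f_d(r)$ be the least number such that every finite $P\subset\mathbb R^d$ has a weak $1/r$-net of at most that size. Thus $f_d(r)=0$ for $r<1$.

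Balogh and Solymosi [4], following Alon [1], used grids to show that weak nets must be superlinear in $r$ even if only collinear heavy sets have to be pierced. For lines, $O(r\log r)$ points suffice [9], and this is sharp for nets contained in $P$ [10]. For general convex sets even the exponent of $r$ is unknown. Alon, Kalai, Matoušek and Meshulam [3] called the size of weak nets "one of the truly important open problems in combinatorial geometry".

**Previous upper bounds.** Alon, Bárány, Füredi and Kleitman [2] proved that $f_d(r)$ is finite. Chazelle et al. [8] proved $f_d(r)\le r^d(\log r)^{O(1)}$, and Matoušek and Wagner [13] gave a simpler proof. The best known bounds are Rubin's [14, 15]. They have the form $O(r^{\alpha_d+\gamma})$, where
$$\alpha_2=\tfrac32,\qquad \alpha_3=2.558,\qquad \alpha_4=3.48,\qquad \alpha_d=\tfrac12\big(d+\sqrt{d^2-2d}\big)\quad(d\ge5).$$
In particular, $\alpha_d=d-\frac12-o(1)$.

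**Previous lower bounds.** Bukh, Matoušek and Nivasch [7] proved $f_d(r)=\Omega(r\log^{d-1}r)$. Recently Bhore, Browne and Zheng [5] obtained the exponent $\frac12\lfloor(\sqrt{8d+25}-1)/2\rfloor$ for $d\ge3$. This equals $3/2$ for $3\le d\le6$, and is $\sqrt{d/2}+O(1)$ in general.

We prove three results.

**Theorem 1.** For every $d\ge3$ and $\gamma>0$,
$$f_d(r)=O_{d,\gamma}\big(r^{d-1+\gamma}\big).$$

**Theorem 2.** Let $d,b\ge2$. Every $P\subseteq\{0,1,\dots,2^b\}^d$ has a weak $1/r$-net of size
$$O_d\big(r^{\lceil d/2\rceil}\,b^{2d+1}\log(rb)\big).$$

**Theorem 3.** Let $s\ge1$ and $d\ge(s^2+5s+2)/2$. For all large $r$ there is a set $P\subseteq\mathbb Z^d\cap[0,r^2]^d$ all of whose weak $1/r$-nets have size $\Omega_s(r^{s+1})$. In particular $f_4(r)=\Omega(r^2)$, and in general the exponent is $\sqrt{2d}-O(1)$.

The exponents compare as follows, ignoring $\gamma$.

| $d$ | 2 | 3 | 4 | 5 | large |
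|---|---|---|---|---|---|
| previous upper bound | 1.5 | 2.558 | 3.48 | 4.437 | $d-\frac12-o(1)$ |
| Theorem 1 (all sets) | – | 2 | 3 | 4 | $d-1$ |
| Theorem 2 ($b=r^{o(1)}$) | 1 | 2 | 2 | 3 | $\lceil d/2\rceil$ |
| Theorem 3 (lower bound) | – | – | 2 | 2 | $\sqrt{2d}-O(1)$ |
| previous lower bound | 1 | 1.5 | 1.5 | 1.5 | $\sqrt{d/2}+O(1)$ |

Theorems 2 and 3, with the trivial lower bound $\lfloor r\rfloor$, give two sharp exponents.

**Corollary 4.** Fix $A\ge2$. Over all $P\subseteq\mathbb Z^d\cap[0,r^A]^d$, the worst-case size of a smallest weak $1/r$-net is $r(\log r)^{O(1)}$ for $d=2$, and $r^2(\log r)^{O(1)}$ for $d=4$.

For unrestricted point sets we do not determine the exponent, and we do not improve the planar bound.

**Method.** Suppose some rule turns $k$ random points of a heavy set $S$ into a point that often lies in the hull of boundedly many *other* random points of $S$. If few rules serve all heavy sets, then about $r^k$ points form a net. A convex combination of about $d/2$ points has this property, provided that its weights have the right orders of magnitude (Section 3).

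The right weights depend on $S$. On a grid there are few orders of magnitude, so we try them all. In general we partition a projection of $P$ to $\mathbb R^{d-1}$. Either $S$ is concentrated in few parts and we recurse, or suitable weights can be read off from the partition. Recursion by partitions comes from [13], and Rubin [15] also uses projection to $\mathbb R^{d-1}$.

## 2. Tools

Implied constants may depend on $d$. A point set is *generic* if its coordinates are algebraically independent. A *sample* is a sequence of independent uniformly random elements. The map $\pi:\mathbb R^d\to\mathbb R^{d-1}$ deletes the last, *vertical*, coordinate.

Besides Ramsey's theorem, we use four standard results.

**(T1) ε-net theorem [9].** Let $\nu$ be a finitely supported probability measure on $\mathbb R^d$, and let $L\ge2$. Some $O_N(L\log L)$ points meet every polytope that has at most $N$ vertices and $\nu$-measure at least $1/L$. (These polytopes have bounded VC-dimension.)

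**(T2) Partition theorem [11].** Let $e\ge2$, and let $n$ be a sufficiently large multiple of $t^e$. A generic $n$-point set in $\mathbb R^e$ can be split into at most $t^e$ parts, each of size at most $2n/t^e$, so that every hyperplane meets the convex hulls of $O(t^{e-1})$ parts.

**(T3) Shallow cuttings [12], in dual form.** Let $C\subset\mathbb R^3$ be finite and generic, and let $\kappa\ge1$. There are $O(1+|C|/\kappa)$ subsets of $C$, each of size $O(\kappa)$, with the following property. If a halfspace contains at most $\kappa$ points of $C$, then one of the subsets contains all these points.

**(T4) Centerpoint theorem.** For any probability weights on a finite set in $\mathbb R^3$, the hulls of all subsets of weight greater than $3/4$ have a common point, called a *centerpoint*. Every halfspace containing a centerpoint has weight at least $1/4$.

**Lemma 5.** Let $\mathcal G$ be a finite family of maps $P^k\to\mathbb R^d$, and let $0<\beta\le1$. Consider the heavy sets $S$ for which there are $g\in\mathcal G$ and a polytope $Q\subseteq\operatorname{conv}S$ with at most $N$ vertices such that
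$$\Pr_{a\in S^k}[g(a)\in Q]\ge\beta .$$
All these sets can be pierced by $O_N(L\log L)$ points, where $L=2|\mathcal G|r^k/\beta$.

*Proof.* Let $\nu$ be the law of $g(a)$ for uniform $g\in\mathcal G$ and $a\in P^k$. Each such $Q$ has $\nu(Q)\ge1/L$. Apply (T1). ∎

## 3. Chains

Put $R=10^4$. A *chain* in $\mathbb R^e$ is a sequence $x_1,\dots,x_m$ together with a basis $\zeta_0,\dots,\zeta_e$ of the affine functions, such that:

- every $\zeta_i$ is positive on the sequence;
- the ratios $\theta_i=\zeta_i/\zeta_{i-1}$ satisfy $\theta_i(x_{l+1})\ge R\,\theta_i(x_l)$ for all $1\le i\le e$ and $l<m$.

These properties survive passing to a subsequence and rescaling the $\zeta_i$ by positive constants.

The next lemma is a version of the pseudo-geometric subsequence lemma of Bukh, Loh and Nivasch [6]. We need an explicit basis, so we include a proof. Write $[y_0,\dots,y_e]$ for the determinant with columns $(1,y_j)$.

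**Lemma 6.** For all $e\ge0$ and $m\ge1$ there is $N$ with the following property. Every sequence of $N$ points in $\mathbb R^e$, any $e+1$ of which are affinely independent, has a subsequence
$$u_1,\dots,u_e,\ x_1,\dots,x_m,\ v_1,\dots,v_e$$
such that $x_1,\dots,x_m$ is a chain with basis
$$\zeta_i(x)=\pm[u_1,\dots,u_i,x,v_{i+1},\dots,v_e].$$

*Proof.* The case $e=0$ is trivial. By Ramsey's theorem, assume that all increasing $(e+1)$-tuples have determinants of the same sign. Change the sign of the bracket if necessary, so that they are positive.

Fix $1\le i\le e$. Consider an increasing $(e+3)$-tuple $(U,u,x,y,v,W)$, where $|U|=i-1$ and $|W|=e-i$. Write $\langle p,p'\rangle=[U,p,p',W]$. Call the tuple *$i$-good* if
$$\langle u,y\rangle\langle x,v\rangle\ge R\,\langle u,x\rangle\langle y,v\rangle .$$

Every long sequence contains an $i$-good tuple. To see this, take $U$ and $W$ from its two ends. The form $\langle\cdot,\cdot\rangle$ is alternating of rank two, and is positive on increasing pairs of the remaining points. On those points we can therefore write $\langle p,p'\rangle=c_pc_{p'}(t_{p'}-t_p)$, with $c_p>0$ and $t_p$ increasing. The condition becomes
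$$\frac{t_y-t_u}{t_x-t_u}\cdot\frac{t_v-t_x}{t_v-t_y}\ge R .$$
Both factors are at least $1$. The smallest gap between consecutive numbers $t_p$ has more than $R$ points on one side. Using this gap as $(u,x)$ or as $(y,v)$, we can make one factor at least $R$.

By Ramsey's theorem, we may now assume that all tuples are $i$-good for all $i$. Take $U=(u_1,\dots,u_{i-1})$, $u=u_i$, $v=v_i$ and $W=(v_{i+1},\dots,v_e)$. Then $\theta_i(x)=\langle u,x\rangle/\langle x,v\rangle$, so goodness is the required growth condition. Finally, the values of the $\zeta_i$ at $u_1,\dots,u_e,x_1$ form an invertible triangular matrix, so the $\zeta_i$ form a basis. ∎

The next lemma gives the weights. Each of its points $a_\alpha$ can supply two of the coordinates $\zeta_l$, which is why about half as many points as coordinates suffice.

**Lemma 7.** Let $x_1,\dots,x_{8k}$ be a chain in $\mathbb R^e$. Split $\{0,\dots,e\}$ into consecutive intervals $B_1,\dots,B_k$, called *blocks*, each of size $1$ or $2$. Put $a_\alpha=x_{8\alpha-4}$, and let $\rho_1,\dots,\rho_k>0$. For $\alpha<k$ and $i=\min B_{\alpha+1}$, suppose that
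$$\omega_\alpha:=\frac{\rho_{\alpha+1}\,\zeta_i(a_{\alpha+1})}{\rho_\alpha\,\zeta_{i-1}(a_\alpha)}
\quad\text{satisfies}\quad
\frac{\theta_i(x_{8\alpha-1})}{100}\le\omega_\alpha\le100\,\theta_i(x_{8\alpha+1}).\tag{1}$$
Then $z=\sum\rho_\alpha a_\alpha/\sum\rho_\alpha$ lies in the interior of a simplex spanned by $e+1$ terms of the chain other than the $a_\alpha$.

*Proof.* Normalize $\sum\rho_\alpha=1$, so that $\zeta_l(z)=\sum_\alpha\rho_\alpha\zeta_l(a_\alpha)$. The ratio of two consecutive terms of this sum,
$$g_\alpha(l)=\frac{\rho_{\alpha+1}\zeta_l(a_{\alpha+1})}{\rho_\alpha\zeta_l(a_\alpha)},$$
increases with $l$. For $i=\min B_{\alpha+1}$, condition (1) gives
$$g_\alpha(i-1)=\frac{\omega_\alpha}{\theta_i(a_{\alpha+1})}\le\frac1{10},\qquad g_\alpha(i)=\frac{\omega_\alpha}{\theta_i(a_\alpha)}\ge10 .$$
So for $l\in B_\alpha$ the terms decay geometrically on both sides of the $\alpha$-th term, and
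$$\rho_\alpha\zeta_l(a_\alpha)\le\zeta_l(z)\le2\rho_\alpha\zeta_l(a_\alpha).$$
Hence $\theta_i(z)$ is within a factor $2$ of $\theta_i(a_\alpha)$ if $B_\alpha=\{i-1,i\}$. It is within a factor $2$ of $\omega_\alpha$ if $i=\min B_{\alpha+1}$.

Put $q_l=x_{8\alpha-6}$ if $l$ is the first element of $B_\alpha$, and $q_l=x_{8\alpha-2}$ if it is the second. The estimates above imply
$$5\,\theta_i(q_{i-1})\le\theta_i(z)\le\tfrac15\,\theta_i(q_i)\qquad(1\le i\le e).$$
Multiplying these inequalities and using the monotonicity of the $\theta_i$, we get
$$0<A_{il}:=\frac{\zeta_i(q_l)/\zeta_i(z)}{\zeta_l(q_l)/\zeta_l(z)}\le5^{-|i-l|}.$$
Thus $A=I+E$, where the nonnegative matrix $E$ has all row sums less than $1/2$. So $A$ is invertible, and the $q_l$ are affinely independent. The solution of $A\lambda=\mathbf 1$ has $\|\lambda\|_\infty<2$, so $\lambda=\mathbf 1-E\lambda$ has positive entries.

Put $\lambda_l'=\lambda_l\zeta_l(z)/\zeta_l(q_l)>0$. Then $\zeta(z)=\sum_l\lambda'_l\zeta(q_l)$ for each basis function $\zeta$, and hence for every affine function. Therefore $\sum\lambda_l'=1$ and $z=\sum\lambda'_lq_l$. ∎

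## 4. Grids: proof of Theorem 2

Put $k=\lceil d/2\rceil$, and let $\mathbf v$ be the vertical unit vector. Let $\mathcal G$ consist of the maps
$$(a_1,\dots,a_k)\longmapsto\frac{\sum_{\alpha\le k'}2^{j_\alpha}a_\alpha}{\sum_{\alpha\le k'}2^{j_\alpha}}+u\,2^{j}\,\mathbf v .$$
The parameters are integers with $1\le k'\le k$, $j_1=0$, $|j_\alpha|,|j|\le Cb$ and $|u|\le4$, where $C=C(d)$ is large. So $|\mathcal G|=O(b^k)$. We check that Lemma 5 applies to every heavy set $S$.

**The horizontal position.** Take any sequence of $N=N(d)$ points of $S$, with repetitions allowed. Colour tuples according to whether their projections are affinely independent. Ramsey's theorem gives a long subsequence whose projections lie in an $e$-flat, $0\le e\le d-1$, with any $e+1$ of them affinely independent. Identify this flat with $\mathbb R^e$ by a coordinate projection, and apply Lemma 6. On the resulting chain, the values of the $\zeta_i$ are positive integers of size at most $2^{O(b)}$.

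Use $k'=\lceil(e+1)/2\rceil\le k$ blocks. Put $\rho_1=1$, and successively choose powers of two $\rho_{\alpha+1}=2^{j_{\alpha+1}}$ so that $\omega_\alpha$ is within a factor $2$ of $\theta_i(x_{8\alpha})$. Then $|j_\alpha|=O(b)$. By Lemma 7, the corresponding combination of $k'$ terms of the sequence projects into the relative interior of an $e$-simplex spanned by the projections of other terms.

Apply this to a sample of $N$ points of $S$. There are $O(b^{k-1})$ choices for $e$, the positions of the terms used, and the exponents. So one choice works with probability $\Omega(b^{1-k})$. Fix it, and fix the best values of the sample points that do not enter the combination.

We obtain $q_0,\dots,q_e\in S$ with affinely independent projections, and a combination $z(a)$ with fixed weights. For an $\Omega(b^{1-k})$ fraction of $a\in S^k$,
$$z(a)=\sum_{l=0}^e\lambda_lq_l+y\,\mathbf v,\qquad\lambda_l>0,\quad\sum\lambda_l=1 .$$

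**The height.** By Cramer's rule, $y$ and the $\lambda_l$ are rationals with numerators and denominators at most $2^{O(b)}$. Classify these tuples $a$ by the numbers $\lfloor\log_2\lambda_l\rfloor$, the sign of $y$, and $\lfloor\log_2|y|\rfloor$ when $y\ne0$. There are $O(b^{d+1})$ classes, so some class contains an $\Omega(b^{-k-d})$ fraction of $S^k$.

Fix a member $a'$ of this class, with data $\lambda'_l,y'$. Put
$$Q=\operatorname{conv}\{q_0,\dots,q_e,z(a')\}\subseteq\operatorname{conv}S .$$
Every $a$ in the class has $\lambda_l\ge\lambda_l'/2$. So for $0\le\sigma\le\frac12$,
$$z(a)+(\sigma y'-y)\mathbf v=\sigma z(a')+\sum_l(\lambda_l-\sigma\lambda'_l)q_l\in Q .$$
If $y=0$, then $z(a)\in Q$. Otherwise $y$ and $y'$ have the same sign, and $2^{j+1}\le|y|,|y'|<2^{j+2}$ for some $|j|=O(b)$. The numbers $\sigma y'-y$ then fill an interval of length at least $2^j$ inside $[-2^{j+2},2^{j+2}]$. This interval contains $u2^j$ for an integer $u$ with $|u|\le4$.

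Hence one map in $\mathcal G$ sends an $\Omega(b^{-k-d})$ fraction of $S^k$ into $Q$. Lemma 5 applies with $L=O(r^kb^{2k+d})$, and $2k+d\le2d+1$. ∎

## 5. Proof of Theorem 1 for $d\ge4$

### 5.1 Spread sets

This subsection applies to all $d\ge3$. We may assume that $P$ is generic and that $n$ is an arbitrarily large multiple of any given integer. Indeed, replace each point by the same number of nearby generic points, and let the perturbation tend to zero. The nets may be taken in a fixed compact set, and a subsequential limit of them is a net for $P$.

Fix $\eta>0$ and an integer $t$. Apply (T2) to $\pi(P)$, and lift the result to a partition of $P$ into at most $t^{d-1}$ *parts*. The *shadow* of a part is the convex hull of its projection. Choose a *representative* in each part, and write $p^*$ for the representative of the part containing $p$.

Call a heavy set $S$ *spread* if, for every hyperplane of $\mathbb R^{d-1}$, the parts whose shadows it meets contain at most $\eta|S|$ points of $S$ in total.

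If $S$ is not spread, then some part contains $\Omega(\eta n/(rt^{d-2}))$ points of $S$. This is an $\Omega(\eta t/r)$ fraction of that part. So all heavy sets that are not spread can be pierced by
$$t^{d-1}f_d\big(C_0r/(\eta t)\big)\tag{2}$$
points, where $C_0=C_0(d)$.

If $S$ is spread, then no part contains more than $\eta|S|$ of its points. Also, for any affine function $\phi$ of $\pi(x)$,
$$\Pr_{p\in S}\big[\operatorname{sign}\phi(p)\ne\operatorname{sign}\phi(p^*)\big]\le\eta .\tag{3}$$
Indeed, if the signs differ, then the zero hyperplane of $\phi$ meets the shadow of the part containing $p$.

### 5.2 Piercing the spread sets

**Proposition 8.** Let $d\ge4$, and let $\eta=\eta(d)$ be small enough. All spread sets can be pierced by $O_t(r^{d-1}\log2r)$ points.

*Proof.* Put $k=d-1$. For each ordered $d$-tuple of distinct representatives, take the affine function of $\pi(x)$ that vanishes at the first $d-1$ of them and equals $1$ at the last. Let $\Xi$ be the set of these functions.

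Each choice of $\phi_1,\psi_1,\dots,\phi_{k-1},\psi_{k-1}\in\Xi$ defines a map
$$g(a_1,\dots,a_k)=\frac{\sum\rho_\alpha a_\alpha}{\sum\rho_\alpha},\qquad\rho_1=1,\qquad\rho_{\alpha+1}=\rho_\alpha\frac{\phi_\alpha(a_\alpha)}{\psi_\alpha(a_{\alpha+1})}.$$
If some weight is undefined or not positive, set $g(a)=a_1$. Let $\mathcal G$ be the family of these maps. It has size $O_t(1)$ and does not depend on $S$.

Let $S$ be spread, and take a sample $p_1,\dots,p_N$ from $S$, where $N=N(d)$ is large. Let $\Xi_l$ consist of the members of $\Xi$ defined by the representatives $p^*_{l'}$ with $l'\ne l$. Call the sample *regular* if:

- its points lie in distinct parts;
- for every $l$, each member of $\Xi_l$, and each difference of two members of $\Xi_l$, has the same sign at $p_l$ as at $p_l^*$.

The family $\Xi_l$ is independent of $p_l$ and has at most $N^d$ members. By (3), the sample is regular with probability at least $1/2$ when $\eta$ is small in terms of $d$.

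**Claim.** In every regular sample, some $g\in\mathcal G$ maps some $k$ sample points into the convex hull of the other sample points.

The claim implies the proposition. One choice of $g$ and of the $k$ positions works with probability $\Omega_t(1)$. Fix the best values of the other $N-k$ points, and let $Q$ be their hull. Then Lemma 5 applies with $\beta=\Omega_t(1)$.

We prove the claim by passing to subsequences several times, always keeping the order. If $N$ is large in terms of $d$, then at least $8k$ points remain at the end.

*Step 1: a chain of representatives.* Apply Lemma 6 to the points $\pi(p_l^*)\in\mathbb R^{d-1}$. This gives a chain with a basis $\xi_0,\dots,\xi_{d-1}$, which we regard as functions on $\mathbb R^d$. Keep only the sample points whose representatives project to this chain.

Each $\xi_i$ vanishes at the representatives of $d-1$ discarded points. So $\xi_i/\xi_i(y^*)\in\Xi$ for each kept point $y$. By regularity, every $\xi_i$ is positive on the kept points. Next, apply regularity to the difference $\xi_i/\xi_i(y^*)-\xi_{i-1}/\xi_{i-1}(y^*)$. For kept points $x,y,w$ in this order, it gives
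$$\frac{\xi_i}{\xi_{i-1}}(x)<\frac{\xi_i}{\xi_{i-1}}(y^*)<\frac{\xi_i}{\xi_{i-1}}(w).\tag{4}$$
Since the projected representatives form a chain, (4) shows that $\xi_i/\xi_{i-1}$ grows by a factor at least $R$ over any three steps along the kept points.

*Step 2: a chain of sample points.* Apply Lemma 6 to the kept points in $\mathbb R^d$. This gives a chain with basis $\zeta_0,\dots,\zeta_d$ and ratios $\theta_i$.

Expand each $\xi_i$ in this basis. The ratio of the absolute values of any two nonzero terms is monotone along the chain, and changes by a factor at least $R$ at each step. So the positions where it lies in $[1/(2d),2d]$ form an interval of bounded length. We can therefore pass to a long interval of the chain on which, for each $i$, one fixed term exceeds every other term in absolute value by a factor $2d$. On this interval,
$$\tfrac12c_i\zeta_{l(i)}\le\xi_i\le2c_i\zeta_{l(i)}$$
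for some index $l(i)$ and some $c_i>0$.

If $l(i)\le l(i-1)$, then $\xi_i/\xi_{i-1}$ could grow by a factor at most $16$, contrary to Step 1. So $l(0)<\dots<l(d-1)$, and exactly one index $j\in\{0,\dots,d\}$ is missed. Rename $\xi_i$ as $\xi_{l(i)}$, and rescale the $\zeta_l$. On the chain we now have
$$\tfrac12\zeta_l\le\xi_l\le2\zeta_l\qquad(l\ne j).\tag{5}$$
Inequality (4) now holds for $\xi_v/\xi_u$ whenever $u<v$ are consecutive elements of $\{0,\dots,d\}\setminus\{j\}$.

*Step 3: choosing the blocks.* We place $j$ in a block with one of its neighbours. If $j=0$ or $j=d$, there is only one choice. Otherwise, by Ramsey's theorem we may assume that
$$\theta_j(x)\,\theta_{j+1}(w)\ge\frac{\xi_{j+1}(y^*)}{\xi_{j-1}(y^*)}\tag{6}$$
holds either for all triples $x,y,w$ in this order, or for none. Use the block $\{j-1,j\}$ in the first case and $\{j,j+1\}$ in the second.

The other $d-1\ge3$ indices form at most two intervals, so two of them are adjacent. Make these two a block, and make all remaining indices singletons. This gives $k=d-1$ blocks.

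*Step 4: choosing the weights.* Keep $8k$ points $x_1,\dots,x_{8k}$ of the chain, and put $a_\alpha=x_{8\alpha-4}$. Fix $\alpha<k$. Write $c^-,c,c^+$ for $x_{8\alpha-1},x_{8\alpha},x_{8\alpha+1}$, and put
$$u=\max(B_\alpha\setminus\{j\}),\qquad v=\min(B_{\alpha+1}\setminus\{j\}),\qquad\Theta=\frac{\xi_v(c^*)}{\xi_u(c^*)} .$$
Choose $\phi_\alpha=\xi_u/\xi_u(c^*)$ and $\psi_\alpha=\xi_v/\xi_v(c^*)$. Both lie in $\Xi$. By (5), the resulting weights satisfy
$$\frac\Theta4\le\Omega:=\frac{\rho_{\alpha+1}\zeta_v(a_{\alpha+1})}{\rho_\alpha\zeta_u(a_\alpha)}\le4\Theta .\tag{7}$$
By (4) and (5),
$$\frac14\,\frac{\zeta_v}{\zeta_u}(c^-)\le\Theta\le4\,\frac{\zeta_v}{\zeta_u}(c^+).\tag{8}$$
We verify (1) in each of the three possible cases.

- **$v=u+1$.** Then $\omega_\alpha=\Omega$, and (1) follows from (7) and (8).

- **$B_\alpha=\{j-1,j\}$.** Then $i=j+1$ and $\omega_\alpha=\Omega/\theta_j(a_\alpha)$. Inequality (6) for the triple $a_\alpha,c,c^+$ gives $\omega_\alpha\le4\theta_{j+1}(c^+)$. Inequality (8) and $\theta_j(c^-)\ge\theta_j(a_\alpha)$ give $\omega_\alpha\ge\theta_{j+1}(c^-)/16$.

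- **$B_{\alpha+1}=\{j,j+1\}$.** Then $i=j$ and $\omega_\alpha=\Omega/\theta_{j+1}(a_{\alpha+1})$. The failure of (6) for the triple $c^-,c,a_{\alpha+1}$ gives $\omega_\alpha\ge\theta_j(c^-)/4$. Inequality (8) and $\theta_{j+1}(c^+)\le\theta_{j+1}(a_{\alpha+1})$ give $\omega_\alpha\le16\theta_j(c^+)$.

Lemma 7 now proves the claim. ∎

Combining Proposition 8 with (2), we get for all $r\ge1$
$$f_d(r)\le t^{d-1}f_d(C_1r/t)+O_t(r^{d-1}\log2r),$$
where $C_1$ depends only on $d$. Choose $t\ge2C_1$ so large that $t^{d-1}(C_1/t)^{d-1+\gamma}\le\frac12$. Induction on $\lfloor\log_2r\rfloor$ gives $f_d(r)\le Ar^{d-1+\gamma}$ for a large constant $A$. ∎

## 6. Proof of Theorem 1 for $d=3$

Step 3 above needs $d\ge4$. In dimension three, we show that a spread set is either pierced using pairs of points, or behaves like a convex curve. In the latter case there is a second recursion.

Let $m$ be large in terms of $\gamma$, and put $N=48m$ and $\delta=1/(10N^4)$. Then choose $\eta$ small in terms of $m$, and finally $t$ large. We use the partition of Section 5.1. Let $S$ be a spread set.

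Call a sample *stable* if its points lie in distinct parts, and replacing any of them by their representatives preserves the orientation of every projected triple. Replace the points one at a time and apply (3). This shows that a sample of size $N'$ from $S'\subseteq S$ is unstable with probability $O(N'^3\eta|S|/|S'|)$. By the choice of $\eta$, this is at most $1/10$ in both uses below.

### 6.1 Sets with many points over a triangle

Suppose that some triangle $T$ with vertices in $S$ has at least $\delta|S|$ points of $\pi(S)$ in its projection. By symmetry, assume that a set $S'$ of at least $\delta|S|/2$ of the corresponding points lies on or below $T$.

Take a stable sample from $S'$ whose size is a large absolute constant. By Ramsey's theorem, it contains points $x_1,\dots,x_8$ with two properties:

- their projections form a convex octagon in this order;
- for all $i<j<k<l$, the segment $x_jx_l$ passes above $x_ix_k$.

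If Ramsey's theorem gives "below" instead, reverse the order.

By stability, the projections still form a convex octagon when $x_2,x_6$ are replaced by $x_2^*,x_6^*$. So in projection, the chords $x_3x_5$, $x_2^*x_6^*$ and $x_1x_7$ cross $x_4x_8$ in this order.

Let $z$ be the point where $x_4x_8$ meets the vertical plane through $x_2^*$ and $x_6^*$. The segment $x_4x_8$ passes above both $x_3x_5$ and $x_1x_7$. Hence $z$ lies above a point of $\operatorname{conv}\{x_1,x_3,x_5,x_7\}$. It also lies on or below $T$, because $x_4$ and $x_8$ do. Therefore
$$z\in\operatorname{conv}\big(T\cup\{x_1,x_3,x_5,x_7\}\big).$$

For each vertical plane through two representatives, take the map sending $(a,a')\in P^2$ to the intersection of the segment $aa'$ with that plane. Define it arbitrarily when the intersection is not a single point. There are $O_t(1)$ such maps. Averaging as in Proposition 8, Lemma 5 applies with $k=2$ and $\beta=\Omega_t(1)$. So $O_t(r^2\log2r)$ points pierce all sets of this kind.

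### 6.2 An arrangement of planes

A family $\mathcal A$ of planes avoiding $P$ splits $P$ into *classes*, one for each occupied cell of the arrangement. For a further plane $h$ avoiding $P$, let $C^+$ and $C^-$ be the subsets of a class $C$ on its two sides. We can choose $\mathcal A$, with $|\mathcal A|\le m$, so that every such $h$ satisfies
$$\sum_C\min(|C^+|,|C^-|)\le\frac{2n\log_2m}{m}.\tag{9}$$

To do so, start with no planes, and keep adding planes that violate (9). The binary entropy of $x$ is at least $2\min(x,1-x)$. So each addition raises the entropy of the class of a random point of $P$ by more than $4(\log_2m)/m$. But $m$ planes give at most $m^3$ classes, and hence entropy at most $3\log_2m$. The process therefore stops before $m$ additions.

Choose a centerpoint $o(C)$ of each class. Add the following $O_{m,t}(1)$ points to the net.

1. Whenever two segments between projected representatives cross, add each point where the vertical line over the crossing meets a plane of $\mathcal A$ transversally.
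2. For each family of subsets of $\{o(C)\}$ whose hulls have a common point, add one common point. By (T4), these points include a centerpoint for every weighting of the $o(C)$.

### 6.3 The remaining sets

Let $S$ be a spread set that is not covered by Section 6.1 and is not pierced by the points just added.

**Half of $S$ lies in at most $12m$ classes.** Take a sample of $N$ points from $S$. A given sample point projects into the triangle of three given others with probability less than $\delta$. So with probability at least $4/5$, the sample is stable and its projection is in convex position.

In such a sample, no $G\in\mathcal A$ has $12$ sign changes around the polygon. Suppose otherwise, and take $y_1,\dots,y_{12}$ in cyclic order on alternating sides of $G$. By stability, the projections of $y_3^*y_9^*$ and $y_6^*y_{12}^*$ cross at a point $o$. Each of the four quadrants they form contains projections of sample points from both sides of $G$. So the vertical line over $o$ meets $\operatorname{conv}S$ on both sides of $G$. Its intersection with $G$ then pierces $S$, a contradiction.

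Such a sample therefore meets at most $12m$ classes, and at most $N/4$ of its points are alone in their class. By symmetry, with probability at least $3/5$ the sample meets at most $12m$ classes and its last point shares a class with an earlier point. Fixing the first $N-1$ points suitably gives at most $12m$ classes that together contain at least $|S|/2$ points of $S$.

**An eighth of $S$ lies in pieces of small total size.** For these classes, give $o(C)$ weight proportional to $|C\cap S|$. The net contains a centerpoint $z$ for these weights, and $z\notin\operatorname{conv}S$. Choose a plane $h$ avoiding $P$, with $z$ strictly on its positive side and $S$ on its negative side.

By (T4), the classes with $o(C)$ on the positive side contain at least $|S|/8$ points of $S$. Keep only these classes. Their points of $S$ lie in the pieces $C^-$. By (T4) again, each kept class has $|C^+|\ge|C|/4$, so $|C^-|\le3\min(|C^+|,|C^-|)$. Now (9) gives
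$$\sum|C^-|\le6n(\log_2m)/m .$$

Let $X$ be the set of numbers $2^im^{-3}$, for integers $i\ge0$, that are at most $12(\log_2m)/m$. For each kept class, let $x_C\in X$ be least such that $|C^-|\le x_Cn$. Then $x_C\le m^{-3}+2|C^-|/n$, so $\sum x_C=O((\log m)/m)$. There are at most $12m$ kept classes, so Cauchy–Schwarz gives $\sum\sqrt{x_C}=O(\sqrt{\log m})$. Hence some kept class satisfies
$$|S\cap C^-|=\Omega\Big(\frac nr\sqrt{\frac{x_C}{\log m}}\Big).\tag{10}$$

**The second recursion.** For each $x\in X$, apply (T3) with $\kappa=xn$ to every class of size greater than $xn/2$. For $x=m^{-3}$, apply it to all classes, of which there are at most $m^3$. For each $x$ we obtain $O(1/x)$ subsets of $P$, each of size $O(xn)$. These subsets do not depend on $S$.

The piece $C^-$ in (10) lies in one of the subsets for $x=x_C$. The set $S$ occupies an $\Omega(1/(r\sqrt{x\log m}))$ fraction of that subset, so a weak net for the subset with this parameter pierces $S$.

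Collecting all cases, for $r\ge1$ we have
$$f_3(r)\le t^2f_3\Big(\frac{C_0r}{\eta t}\Big)+\sum_{x\in X}\frac{C_2}{x}\,f_3\big(C_2r\sqrt{x\log m}\big)+O_{m,t}(r^2\log2r),$$
where $C_0$ and $C_2$ are absolute constants.

Substitute the inductive bound $f_3(r')\le Ar'^{\,2+\gamma}$. The sum is at most
$$Ar^{2+\gamma}\cdot O_\gamma\big((\log m)^{1+\gamma}m^{-\gamma/2}\big),$$
which is at most $\frac14Ar^{2+\gamma}$ for large $m$. With $m$ and $\eta$ fixed, the first term is at most $\frac14Ar^{2+\gamma}$ for large $t$. For such $m$ and $t$, all arguments of $f_3$ on the right are at most $r/2$. The induction on $\lfloor\log_2r\rfloor$ therefore closes for large $A$. This completes the proof of Theorem 1. ∎

## 7. The lower bound: proof of Theorem 3

We use a quadratic lift and a counting scheme as in Bhore, Browne and Zheng [5]. The improvement comes from replacing their exact hyperplanes by rounded ones, and accounting for the covariance of each net point.

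It suffices to take $d=(s^2+5s+2)/2$. Put $q=\lfloor r/(2s+2)\rfloor$ and $[q]=\{1,\dots,q\}$. Let $P$ be the image of $[q]^s\times[(s+1)q]$ under the map
$$(x,y)\longmapsto\big((x_i)_i,\ (x_ix_j)_{i\le j},\ y,\ (yx_i)_i\big)\in\mathbb Z^d .$$
All coordinates lie in $[0,r^2]$. For $a\in[q]^s$ and $c\in[q]$, let $H_{a,c}\subset P$ be the image of the $q^s$ points with
$$y=c+\lfloor a\cdot x/q\rfloor .$$
Any subset containing at least half of $H_{a,c}$ is heavy.

Suppose $z\in\operatorname{conv}H_{a,c}$. A representation of $z$ as a convex combination is a probability distribution on $H_{a,c}$. The mean $\mu$ and covariance matrix $\Sigma$ of $x$ are determined by $z$ alone. Fix orthonormal eigenvectors $u_i$ of $\Sigma$, with eigenvalues $\sigma_i^2$. Then $\sigma_i=O(q)$. Put $\ell_i(x)=u_i\cdot(x-\mu)$ and
$$D_z=\{x\in[q]^s:\ |\ell_i(x)|\le\sqrt s\,\sigma_i\text{ for all }i\}.$$

We have $\mathbb E\sum_{\sigma_i>0}\ell_i^2/\sigma_i^2\le s$, and $\ell_i=0$ almost surely when $\sigma_i=0$. So every representation of $z$ uses a point with $x\in D_z$. Counting lattice points in a box gives
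$$|D_z|=O\Big(\prod_i(1+\sigma_i)\Big).\tag{11}$$

Next we bound the number of pairs $(a,c)$ with $z\in\operatorname{conv}H_{a,c}$. On $H_{a,c}$, the error $w=y-c-a\cdot x/q$ satisfies $|w|\le1$. Hence $|\mathbb E[w\ell_i]|\le\sigma_i$. On the other hand,
$$\mathbb E[w\ell_i]=\mathbb E[y\ell_i]-\sigma_i^2\,(a\cdot u_i)/q ,$$
and $\mathbb E[y\ell_i]$ is determined by $z$. Together with $|a\cdot u_i|=O(q)$, this confines $a\cdot u_i$ to an interval of length $O(q/(1+\sigma_i))$. For each $a$, the bound $|\mathbb Ew|\le1$ leaves at most three values of $c$. Since $\sigma_i=O(q)$, the number of pairs is
$$O\Big(q^s\Big/\prod_i(1+\sigma_i)\Big).\tag{12}$$

Let $Z$ be a weak $1/r$-net for $P$. For each $z\in Z$ and each $(a,c)$ with $z\in\operatorname{conv}H_{a,c}$, mark the triples $(a,c,x)$ with $x\in D_z$. By (11) and (12), each $z$ marks $O(q^s)$ triples.

For each $(a,c)$, the hull of the unmarked points of $H_{a,c}$ misses $Z$. So these points are not heavy, and at least half of $H_{a,c}$ is marked. Thus at least $q^{2s+1}/2$ triples are marked, and $|Z|=\Omega(q^{s+1})=\Omega(r^{s+1})$. ∎
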